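# The four-sphere has no $C^0$ symplectic structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $S^{2n}$ has no atlas whose transition maps are $C^0$-limits of symplectic embeddings, unless $n=1$ or possibly $n=3$. This answers a question of Hofer for $S^4$ and for every sphere of dimension at least eight. The obstruction is a stable homotopy remnant of an almost complex structure, which we construct on every topological symplectic manifold using microlocal sheaves of spectra. It also obstructs topological contact structures.

## 1. Introduction

A homeomorphism between open subsets of $\mathbb R^{2n}$, $n\ge1$, is *symplectic* if it is locally a uniform limit of smooth symplectic embeddings [BO]. A *topological symplectic manifold* is a topological manifold with an atlas whose transition maps are symplectic homeomorphisms. If the atlas is smooth, the Gromov–Eliashberg theorem says that it defines an ordinary symplectic structure.

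Müller and Spaeth [MS] developed the contact analogue. Their topological automorphisms are uniform limits of contact maps whose conformal factors also converge uniformly. By a *topological contact manifold* we mean one with an atlas in standard contact $\mathbb R^{2m+1}$ whose transition maps are locally of this kind.

The basic existence question, usually attributed to Hofer, is whether $S^{2n}$ can be a topological symplectic manifold for $n\ge2$ (see [McS, Ch. 14], [J]). The two classical obstructions are the class $[\omega]$ and the almost complex structure. Both are defined using derivatives of the transition maps.

**Previous results.** Joksimović [J] ruled out these spheres when the transition maps are also bi-Lipschitz. Cristofaro-Gardiner and Zhang [CZ] have announced that topological symplectic manifolds carry bi-Lipschitz structures. That excludes certain non-smoothable four-manifolds, but no smooth manifold. Asano, Ike, Kuo and Li [AIKL] proved $C^0$-invariance of the Maslov data of smooth Legendrians in cosphere bundles. To my knowledge, no orientable smooth manifold of even dimension was known to lack a topological symplectic structure.

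**Theorem A.** *If $S^{2n}$ is a topological symplectic manifold, then $n=1$ or $n=3$.*

These are exactly the almost complex spheres [BS]. The case of $S^6$ remains open, and our obstruction cannot decide it.

Let $\mathbb S$ be the sphere spectrum. A *spherical fibration* is a local system $\xi$ of shifts of $\mathbb S$, and a *section* is a map $\mathbb S\to\xi$. A vector bundle $W$ gives a spherical fibration $S^W$ with its zero section.

For a topological manifold $M$ with diagonal $\Delta:M\to M\times M$, put $\tau_M=(\Delta^!\mathbb S)^{-1}$. Let $a_M$ be the section dual to $\Delta^!\mathbb S\to\Delta^*\mathbb S=\mathbb S$. Exchanging the two factors makes $(\tau_M,a_M)$ an object over $M\times BC_2$, where $C_k$ denotes the cyclic group of order $k$. For any smooth structure on $M$, this object is $S^{TM}$ with its zero section and the involution $-1$.

**Theorem B.** *Let $M^{2n}$ be a topological symplectic manifold and let $k\in\{3,4\}$. There is a spherical fibration $\xi$ over $M\times BC_k$ with a section $a$ such that:*

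1. *Over each $\{x\}\times BC_k$, the pair $(\xi,a)$ is $S^{\mathbb C^n}$ with its zero section, the generator acting by $e^{2\pi i/k}$.*
2. *Over $M\times\mathrm{pt}$, the pair $(\xi,a)$ is $(\tau_M,a_M)$. If $k=4$, this holds over $M\times BC_2$.*

On an almost complex manifold, scalar multiplication on $TM$ provides such a pair. Theorem B produces one without derivatives.

**Corollary C.** *In the following statements the atlas need not be related to the smooth structure.*

1. *Let $M^{2n}$ be a closed connected smooth manifold with $H^i(M;\mathbb F_3)=0$ for $i=1,2,3$ and $p_1(M)\equiv0 \bmod 3$. If $M$ is topological symplectic, then $3$ divides $n\chi(M)$.*
2. *If a smooth manifold is topological symplectic or topological contact, then its odd Stiefel–Whitney classes vanish.*

For example, $S^4\times S^4$ is not topological symplectic. The five-manifold $SU(3)/SO(3)$ has $w_3\ne0$, so it is not topological contact.

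**Outline.** We quantize $\phi\times\bar\phi$ locally for every symplectic homeomorphism $\phi$ (§5). Suitably rigidified, the quantization is unique up to contractible choice, so local constructions glue (§6). We apply this to the graphs of $1,\sigma,\sigma^{-1}$ in $M^k\times\bar M^k$, where $\sigma$ is the cyclic permutation. Composing morphisms between these three Lagrangians gives $(\xi,a)$.

The construction is suggested by the Chen–Ruan obstruction bundle [CR]. I know the commutator trick in §5 from Buhovsky, Humilière and Seyfaddini [BHS]. The use of limits of sheaf kernels follows [AI] and [GV].

## 2. Theorem B implies Theorem A and Corollary C

The transition maps preserve orientation, so $M$ is orientable. By (1) and (2) of Theorem B, $\xi$ is orientable too.

**Proof of Corollary C(1).** Take $k=3$ and use $\mathbb F_3$ coefficients. Let $u\in H^2(BC_3)$ be the Euler class of the standard character. Let $\Theta$ be the Thom class of $\xi$, and put $e=a^*\Theta$.

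Write $P^1\Theta=q\Theta$ for the Steenrod power. For a vector bundle, Wu's formula gives $q=p_1$. By hypothesis,
$$H^4(M\times BC_3)=H^4(M)\oplus\mathbb F_3u^2.$$
Theorem B therefore gives $q=nu^2$, and so $P^1e=nu^2e$.

The operation $P^1:H^{2n-4}(M)\to H^{2n}(M)$ is multiplication by $\pm p_1(M)=0$. Hence integration over $M$ commutes with $P^1$. By Theorem B(2), $\int_Me=\pm\chi(M)\in H^0(BC_3)$. Thus $0=P^1\chi(M)=n\chi(M)u^2$. ∎

**Proof of Theorem A.** Corollary C(1) excludes $n=2$. For general $n$, take $k=3$. Let $Q=S^{2n-1}/C_3$ be the lens space, with canonical line bundle $z$, and pull $(\xi,a)$ back to $S^{2n}\times Q$.

The bundle $nz$ has a nowhere zero section, so $a$ is nullhomotopic over $\{x\}\times Q$. Choose a nullhomotopy, and pull back along the map $D^{2n}\to S^{2n}$ that collapses the boundary to $x$. Over $D^{2n}\times Q$ the fibration is $S^{nz}$. We obtain a stable fibrewise map
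$$Q\times S^{2n}\longrightarrow S^{nz}$$
over $Q$. Its degree on each fibre is the Euler number of $S^{2n}$, up to sign, by Theorem B(2). So the degree is $\pm2$.

The $K$-theory Thom class pulls back to $y$ times the Bott class, where $y$ is an element of rank $\pm2$ in
$$K^0(Q)=\mathbb Z[z]/\big(z^3-1,\ (z-1)^n\big)$$
(see [At, §2.7] for this ring). The Adams operation $\psi^4$ is the identity on $K^0(Q)$. Applying $\psi^4$ to the Thom class therefore gives
$$(1+z+z^2+z^3)^n\,y=4^n\,y .$$
Send $z$ to $\zeta=e^{2\pi i/3}$ in the local ring $\mathbb Z[\zeta]/(\zeta-1)^n$, where $y$ becomes a unit. It follows that $(\zeta-1)^n$ divides $4^n-1$.

We have $(\zeta-1)^2=(3)$ as ideals, and the $3$-adic valuation satisfies $v_3(4^n-1)=1+v_3(n)$. Hence $n\le2+2v_3(n)$, which forces $n\le3$. ∎

**Proof of Corollary C(2).** Take $k=4$. The mod $2$ Euler class of $(\xi,a)$ restricts on $M\times BC_2$ to $\sum_i w_i(M)\,t^{2n-i}$, where $t$ generates $H^1(BC_2;\mathbb F_2)$. The restriction $H^*(BC_4;\mathbb F_2)\to H^*(BC_2;\mathbb F_2)$ vanishes in odd degrees. So $w_i(M)=0$ for odd $i$.

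Now let $X^{2m+1}$ be topological contact. The limiting conformal factor $f$ of a transition map $\phi$ is determined by $\phi$ [MS, Prop. 4.1]; indeed $e^{(m+1)f}$ is the Radon–Nikodym derivative of $\phi$. Hence the maps
$$(x,s)\mapsto(\phi(x),\,s-f(x))$$
satisfy the cocycle condition. They are symplectic homeomorphisms for $d(e^s\alpha)$, where $\alpha$ is the standard contact form. They define a principal $\mathbb R$-bundle over $X$, which is trivial. So $X\times\mathbb R$ is topological symplectic, and the first case applies. ∎

## 3. Tamarkin categories

Sheaves take values in spectra, categories are $\infty$-categories, and $\operatorname{Hom}$ is the mapping spectrum. The microlocal theory of [KS] holds with these coefficients; see [Z1, §3].

Let $N$ be a finite-dimensional real vector space. Define $\mathcal T(T^*N)\subset\operatorname{Sh}(N\times\mathbb R_t)$ as the left orthogonal of the sheaves microsupported in $\{p_t\le0\}$. For an object $F$, let $ss(F)\subset T^*N$ be the closure of
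$$\{(x,p/p_t):(x,t;p,p_t)\in SS(F),\ p_t>0\}.$$

The category $\mathcal T=\mathcal T(\mathrm{pt})$ is symmetric monoidal under convolution and acts on $\mathcal T(T^*N)$. All $\mathcal T$-linear categories below are stable and presentable, and all $\mathcal T$-linear functors preserve colimits.

The functor $F\mapsto[F]=F\boxtimes\mathbb S_{[0,\infty)}$ embeds $\operatorname{Sh}(N)$ fully faithfully in $\mathcal T(T^*N)$. For a linear subspace $Y$ we write $[Y]=[\mathbb S_Y]$. Its microsupport is $Y\times Y^\perp$.

We use the following known results.

**(T1) Localization** [KSZ]. For $O\subset T^*N$ open, let $\mathcal T(O)$ be the left orthogonal of $\{F:ss(F)\cap O=\varnothing\}$. Its inclusion has a $\mathcal T$-linear right adjoint $P_O$, which exhibits $\mathcal T(O)$ as the quotient by that subcategory.

**(T2) Kernels and Künneth formula** [KSZ], [Z1]. We have $P_{O\times O'}=P_O\boxtimes P_{O'}$. Integral kernels identify $\mathcal T$-linear functors $\mathcal T(O)\to\mathcal T(O')$ with objects of $\mathcal T(O'\times O)$, and $P_{O'\times O}A=P_{O'}AP_O$. We always reverse the sign of the source covector of a kernel. The identity has kernel $[\Delta_N]$.

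**(T3) Fourier transform** [T, §3], [Z2]. On $N_1\times N_2$, the kernel $\mathbb S_{\{t+\langle x_2,y_2\rangle\ge0\}}$ defines a $\mathcal T$-linear equivalence. On microsupports it exchanges position and momentum in $N_2$, up to sign. Its inverse has the same form, up to sign and shift. It takes $[Y_1\times Y_2]$ to a shift of $[Y_1\times Y_2^\perp]$.

**(T4) Hamiltonian isotopies** [GKS]; see [Z1, §5] for these coefficients. Let $h=(h_s)$ be generated by a compactly supported Hamiltonian $H_s$. There is a unique family of kernels that is the identity at $s=0$ and has microsupport in
$$\{(h_s(z),\,z,\,s,\,-H_s(h_sz))\}.$$
Its value $K_h$ at $s=1$ is an equivalence, with $ss(K_hF)=h_1(ssF)$. Moreover $K_{hh'}\cong K_hK_{h'}$. We also write $h$ for $h_1$, the isotopy being understood.

**(T5) Lenses** [GV, §3], [Z1, §3]. Let $f\ge0$ be smooth and compactly supported on $N$. Suppose $(x,-s\,df_x)\in O$ for all $x\in\operatorname{supp}f$ and $s\in[0,1]$. Then $D_f=\mathbb S_{\{0\le t<f(x)\}}$ lies in $\mathcal T(O)$.

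By (T1), $P_OF=0$ if and only if $ss(F)$ misses $O$. Consequently $\mathcal T(O)$ is generated under colimits by the $\mathcal T(O')$ with $O'\Subset O$.

An equivalence $\Psi$ *covers* a homeomorphism $\psi$ if $\Psi\mathcal T(O)=\mathcal T(\psi O)$ for all open $O$. In that case $\Psi P_O\cong P_{\psi O}\Psi$. By (T2), external products of such equivalences cover the product maps. If $\psi$ is a symplectomorphism, uniqueness in (T4) gives $\Psi K_h\Psi^{-1}\cong K_{\psi h\psi^{-1}}$.

**Lemma 3.1.** *Let $F\in\mathcal T(T^*(N\times\mathbb R_s))$. If $p_s=0$ on $ss(F)\cap(O\times T^*\mathbb R)$, then $P_O(F|_s)$ is independent of $s$ up to isomorphism.*

*Proof.* By (T2), $F'=(P_O\boxtimes\mathrm{id})F$ is killed by $\mathrm{id}\boxtimes P_{\{p_s\ne0\}}$. Its Fourier transform in $s$ is therefore supported on $N\times\{0\}$. So $F'$ is pulled back from $N$. ∎

A $\mathcal T$-linear category has translations $T_a$ and natural maps $\theta_a:\mathrm{id}\to T_a$ for $a\ge0$. These are induced by $\mathbb S_{[0,\infty)}\to\mathbb S_{[a,\infty)}$. If $a_j\downarrow0$, then
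$$\operatorname*{colim}_jT_{-a_j}F=F,\tag{3.1}$$
because this holds for the unit of $\mathcal T$.

An *$a$-interleaving* is a pair $u:F\to T_aF'$, $v:F'\to T_aF$ with $uv\simeq\theta_{2a}$ and $vu\simeq\theta_{2a}$. We omit translations of morphisms from the notation. The infimum of such $a$ is a pseudodistance $d(F,F')$, and limits of objects refer to $d$.

All $\mathcal T$-linear functors are $1$-Lipschitz for $d$. This includes composition and external product with a fixed kernel. By (3.1), $d(F,0)=0$ implies $F=0$.

**Lemma 3.2** ([AI], [GV]). *Cauchy sequences converge.*

*Proof.* We recall the argument, which does not depend on the coefficients. Pass to a subsequence with $2^{-j}$-interleavings between $F_j$ and $F_{j+1}$. Put $a_j=2^{1-j}$ and $F=\operatorname{colim}T_{-a_j}F_j$.

For $i>j$, the cone of $T_{-a_j}F_j\to T_{-a_i}F_i$ is killed by $\theta_{4a_j}$. A sequential colimit is the cone of a map between direct sums. So the cone of $w:T_{-a_j}F_j\to F$ is killed by $\theta_c$, where $c=8a_j$.

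Hence there are $v_1,v_2$ with $v_1w=\theta_c$ and $wv_2=\theta_c$. The maps $\theta_{2c}w$ and $v_1wv_2$ form a $2c$-interleaving. ∎

## 4. Linear Lagrangians

Put $\operatorname{Hom}_O(F,F')=\operatorname{Hom}(P_OF,P_OF')$. Let $\mathcal H(F,F')$ be the sheaf on $T^*N$ associated with this presheaf. It is supported in $ss(F)\cap ss(F')$, and these sheaves have composition maps.

**Lemma 4.1.** *For $F\in\operatorname{Sh}(N)$ there is a natural isomorphism $F\to\mathcal H([N],[F])|_N$, where $N$ is the zero section.*

*Proof.* For $\Omega\subset N$ open, $[\mathbb S_\Omega]\to[N]$ is invertible over $T^*\Omega$. This gives the natural map $\Gamma(\Omega;F)\to\operatorname{Hom}_{T^*\Omega}([N],[F])$.

Let $O$ be a neighbourhood of $(x,0)$. Choose a small radial bump function $f$, centred near $x$ but not at $x$, such that $f(x)>0$, $df_x\ne0$, and (T5) applies.

The cone of $\iota:D_f\to[N]$ is $\mathbb S_{\{t\ge f\}}$, whose microsupport is the graph of $-df$. So $\iota$ is invertible over a smaller neighbourhood $O'$ of $(x,0)$. Comparing sections over $\{t<f\}$ and $\{t<0\}$ gives
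$$\operatorname{Hom}(D_f,T_a[F])=\Gamma(\{f>a\};F)\qquad(a\ge0).\tag{4.1}$$
Since $D_f\in\mathcal T(O)$, restriction from $O$ to $O'$ factors as
$$\operatorname{Hom}_O([N],[F])\xrightarrow{\ \iota^*\ }\Gamma(\{f>0\};F)\longrightarrow\operatorname{Hom}_{O'}([N],[F]).$$
The second arrow is the natural map. Also, the natural map followed by $\iota^*$ is restriction of sections of $F$. So the two direct systems have the same colimit. ∎

Say that $Y'$ lies *between* subspaces $Y$ and $Y''$ if
$$Y\cap Y''\subset Y'=(Y\cap Y')+(Y'\cap Y'').$$
Choosing complements shows that the three are then coordinate subspaces for a common basis. In each coordinate, $Y'$ agrees with $Y$ or with $Y''$.

Write $h(Y,Y')=\operatorname{Hom}([Y],[Y'])$. This is the invertible spectrum $\Gamma_{Y\cap Y'}(Y';\mathbb S)=S^{-Y'/(Y\cap Y')}$.

**Lemma 4.2.** *Let $Y,Y',Y''\subset N$ be linear subspaces.*

*(a) The map from $h(Y,Y')$ to each stalk of $\mathcal H([Y],[Y'])$ on $ss[Y]\cap ss[Y']$ is an isomorphism.*

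*(b) If $Y,Y',Y''$ are coordinate subspaces for a common basis, composition induces an isomorphism of sheaves on $ss[Y]$:*
$$\mathcal H([Y'],[Y''])|_{ss[Y]}\longrightarrow\mathcal Hom\big(\mathcal H([Y],[Y']),\ \mathcal H([Y],[Y''])\big).$$

*(c) If $Y'$ lies between $Y$ and $Y''$, then composition $h(Y,Y')\otimes h(Y',Y'')\to h(Y,Y'')$ is an isomorphism.*

*Proof.* Any two subspaces are coordinate subspaces for a common basis. So in (a) and (b) a partial Fourier transform reduces us to $Y=N$. Then (a) follows from Lemma 4.1.

In (b), Lemma 4.1 identifies the target with $\mathcal Hom(\mathbb S_{Y'},\mathbb S_{Y''})$. Both sides are constant on $Y'\cap Y''$ with value $h(Y',Y'')$, and zero elsewhere. By naturality, the map respects these identifications.

Statement (c) is a tensor product of one-dimensional statements. Each of them is composition with an identity morphism. ∎

Objects at distance zero need not be isomorphic. For linear Lagrangians they are locally isomorphic.

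**Lemma 4.3.** *Let $F\in\mathcal T(O)$ satisfy $d(F,P_O[Y])=0$. Then every point of $O$ has a neighbourhood $O'$ with $P_{O'}F\cong P_{O'}[Y]$.*

*Proof.* Near a point outside $ss[Y]$, both objects vanish. Otherwise we may assume by (T3) that $Y=N$ and that the point is $(x,0)$. Take $f,\iota,O'$ as in Lemma 4.1, and put $L=P_O[N]$.

For small $a\ge0$ the set $\{f>a\}$ is a ball. By (4.1), each $w:L\to T_aL$ then has an integer degree, defined by
$$w\iota=\deg(w)\,\theta_a\iota .$$
The degree is multiplicative, and $w=\deg(w)\theta_a$ over $O'$.

Choose $\epsilon_j$-interleavings $u_j:L\to T_{\epsilon_j}F$ and $v_j:F\to T_{\epsilon_j}L$, with $\sum\epsilon_j$ small. The composite $(v_ju_{j+1})(v_{j+1}u_j)$ is a map $\theta$. Hence $v_{j+1}u_j$ has degree $\pm1$.

Consider the direct system with successive arrows $v_1,u_1,v_2,u_2,\dots$, translated so that the translation parameters increase to $0$. By (3.1), its $F$-terms have colimit $F$. Over $O'$ its $L$-terms are joined by maps $\pm\theta$, so they have colimit $P_{O'}L$. ∎

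## 5. Quantizing symplectic homeomorphisms

The first lemma is a sheaf version of Viterbo's $C^0$-continuity theorem [V].

**Lemma 5.1.** *Let $c_j$ be isotopies of $T^*N$ whose Hamiltonians are supported in a fixed compact set $Z$. Suppose their time-one maps converge uniformly to the identity. Then $P_OK_{c_j}P_O\to P_O$ for every bounded open set $O$.*

*Proof.* A linear change of variables, a partial Fourier transform and a shift take $[\Delta_N]$ to $[N']$, where $\dim N'=2\dim N$. Let $F_j$ be the image of the kernel of $K_{c_j}$. Then $ss(F_j)\subset\{|p|\le\epsilon_j\}$ with $\epsilon_j\to0$.

Choose $x_0\in N'$ outside the projection of the image of $Z\times Z$. Apply Lemma 3.1 to the family in (T4). It shows that $F_j\cong[N']$ over a neighbourhood of $x_0$.

The Fourier transform of $F_j$ is supported in $\{|p|\le\epsilon_j\}$. Up to a fixed shift, $F_j$ is recovered from it by the kernel $\mathbb S_{\{t\ge\langle x,p\rangle\}}$. On $\{|x-x_0|<r,\ |p|\le\epsilon_j\}$, this kernel is $r\epsilon_j$-interleaved with $\mathbb S_{\{t\ge\langle x_0,p\rangle\}}$.

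So over the ball $|x-x_0|<r$, the object $F_j$ is $r\epsilon_j$-interleaved with the constant family with value $F_j|_{x_0}$. That family is $[N']$. Take $r$ large enough that the image of $O\times O$ lies over this ball, and apply (T2). ∎

From now on $V=\mathbb R^n$ and $E=T^*V$. The next lemma assumes nothing about the maps away from one point.

**Lemma 5.2.** *Let $B\subset E$ be an open neighbourhood of $x$. There is a neighbourhood $U$ of $x$ with the following property. If compactly supported Hamiltonian diffeomorphisms $h_j$ converge to the identity uniformly on $B$, then*
$$(P_UK_{h_j}P_U)\boxtimes(P_UK_{h_j}^{-1}P_U)\longrightarrow P_U\boxtimes P_U .$$

*Proof.* Translations of $E$ are covered by affine changes of variables on $V\times\mathbb R_t$. So we may assume $x=0$.

Let $r_s$ be the rotation of $V\times V$ through the angle $\pi s/2$, so that $r_1(v,v')=(v',-v)$. It acts on sheaves by push-forward. It acts on $E\times E$ by a Hamiltonian flow that preserves round balls.

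Cut off its Hamiltonian radially. This gives a flow $R_s$ whose Hamiltonian is supported in a compact ball $Z\subset B\times B$, and which equals $r_s$ on a smaller ball $O$ about $0$. The Hamiltonian of $r_{-s}R_s$ vanishes on $O$. Lemma 3.1, applied to the corresponding family of kernels, gives
$$K_RP_O\cong r_1P_O.\tag{5.1}$$

Put $\tilde h_j=h_j\times\mathrm{id}$ and $\tilde K_j=K_{h_j}\boxtimes\mathrm{id}$, and consider the isotopies
$$c_{j,s}=\tilde h_jR_s^{-1}\tilde h_j^{-1}R_s .$$
Their Hamiltonians are supported in $Z\cup\tilde h_j(Z)$, hence in a fixed compact set. The maps $\tilde h_j^{\pm1}$ converge to the identity uniformly near $Z$. So $\tilde h_jR_1^{-1}\tilde h_j^{-1}\to R_1^{-1}$ uniformly on all of $E\times E$, and $c_{j,1}\to\mathrm{id}$ uniformly.

Choose $U$ with $U\times U\Subset O$ and $U=-U$. For large $j$, the functor $\tilde K_j^{-1}$ takes $\mathcal T(U\times U)$ into $\mathcal T(O)$. Using (5.1) twice gives
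$$K_{c_j}P_{U\times U}\cong\tilde K_j\,r_1^{-1}\tilde K_j^{-1}r_1\,P_{U\times U}\cong(K_{h_j}\boxtimes K_{h_j}^{-1})P_{U\times U}.$$
Now apply Lemma 5.1. ∎

Fix $k$, and regard $\mathcal T(E^k\times E^k)$ as the category of endofunctors of $\mathcal T(E^k)$. Write $\hat U=U^{2k}$ and $\hat\phi=\phi^{\times2k}$. For $g\in S_k$, let $Y_g\subset V^k\times V^k$ be the graph of the permutation $g$. Then $[Y_g]$ is the kernel of the permutation functor. Its microsupport is the graph $\Lambda_g\subset E^k\times E^k$ of $g$.

Let $A_h$ be conjugation by $K_h^{\boxtimes k}$, an autoequivalence of $\mathcal T(E^k\times E^k)$. It covers $\hat h$, and it commutes up to isomorphism with the diagonal action of $S_k$. It also satisfies
$$A_{hh'}\cong A_hA_{h'},\qquad A_h[Y_g]\cong[Y_g].\tag{5.2}$$
Up to reordering the variables, the kernel of $P_{\hat U}A_hP_{\hat U}$ is the $k$-th external power of the kernel in Lemma 5.2. So in the situation of that lemma,
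$$A_{h_j}P_{\hat U'}\longrightarrow P_{\hat U'}\qquad\text{for every }U'\Subset U.\tag{5.3}$$
We dropped the projector on the left because $h_j(U')\subset U$ for large $j$.

Let $\phi$ be a symplectic homeomorphism. A symplectic embedding of a ball extends, after restriction to a smaller ball, to a compactly supported Hamiltonian diffeomorphism of $E$. This is the extension after restriction principle [McS]. So near any point $x$, the map $\phi$ is a uniform limit of such diffeomorphisms $h_j$. By degree theory, $h_j^{-1}\to\phi^{-1}$ uniformly near $\phi(x)$.

**Definition.** A *quantization* of $\phi:U\to\phi U$ is a $\mathcal T$-linear equivalence $A:\mathcal T(\hat U)\to\mathcal T(\widehat{\phi U})$ that covers $\hat\phi$ and has the following property. Each point of $U$ has a neighbourhood $U'$ and a sequence $h_j\to\phi$, uniformly on $U'$, such that $A_{h_j}P_{\hat U'}\to AP_{\hat U'}$.

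**Proposition 5.3.** *Let $x$ be a point of the domain of $\phi$.*

*(a) The restriction of $\phi$ to some neighbourhood of $x$ has a quantization.*

*(b) Quantizations are closed under restriction, composition, inversion and conjugation by $S_k$.*

*(c) A quantization of the identity is isomorphic to the identity on $\mathcal T(\hat U')$, for some neighbourhood $U'$ of $x$.*

*(d) If $A$ quantizes $\phi$, then $AP_{\hat U'}[Y_g]\cong P_{\widehat{\phi U'}}[Y_g]$ for all $g\in S_k$ and some neighbourhood $U'$ of $x$.*

*Proof.* We repeatedly use that $O'\Subset O$ implies $\hat h_j(O')\subset\hat\phi(O)$ and $\hat\phi(O')\subset\hat h_j(O)$ for large $j$.

(a) The maps $h_i^{-1}h_j$ converge to the identity uniformly near $x$ as $i,j\to\infty$. The neighbourhood in Lemma 5.2 does not depend on the sequence. So by (5.3), the sequence $A_{h_j}P_{\hat U}$ is Cauchy for small $U$. The same holds for $A_{h_j}^{-1}P_{\widehat{\phi U}}$. Let $A$ and $A'$ be limits, given by Lemma 3.2.

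For $O'\Subset O\subset\hat U$, the cone of $P_{\hat\phi O}AP_{O'}\to AP_{O'}$ is a limit of zero objects, so it vanishes. Hence $A\mathcal T(O)\subset\mathcal T(\hat\phi O)$. Likewise $A'\mathcal T(\hat\phi O)\subset\mathcal T(O)$.

For $U'\Subset U$, the functor $A'AP_{\hat U'}$ is a limit of the functors $A_{h_j}^{-1}P_{\widehat{\phi U}}A_{h_j}P_{\hat U'}$. For large $j$ these are isomorphic to $P_{\hat U'}$. Apply Lemma 4.3 to the diagonal kernel. After shrinking $U'$, we get $A'A\cong\mathrm{id}$ on $\mathcal T(\hat U')$. The same argument applies to $AA'$. Thus $A$ restricts to an equivalence covering $\hat\phi$.

(b) Restriction and conjugation are clear. For composition, let $A$ and $A'$ be approximated using $h_j$ and $h_j'$. For small $U'$, the Lipschitz property of composition gives $A_{h_j'h_j}P_{\hat U'}\to A'AP_{\hat U'}$.

For inversion, note that $A_{h_j}A^{-1}P_{\widehat{\phi U'}}\to P_{\widehat{\phi U'}}$. Then apply the isometries $A_{h_j}^{-1}$.

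(c) By (5.3), $d(AP_{\hat U'},P_{\hat U'})=0$ for small $U'$. Apply Lemma 4.3 to the diagonal kernel.

(d) Let $O\Subset\widehat{\phi U'}$. By (5.2), $P_OA_{h_j}P_{\hat U'}[Y_g]\cong P_O[Y_g]$ for large $j$. So $P_OAP_{\hat U'}[Y_g]$ is at distance zero from $P_O[Y_g]$. Apply Lemma 4.3. ∎

## 6. Proof of Theorem B

Let $M$ be a topological symplectic manifold, with its atlas closed under restriction. The isomorphisms in Proposition 5.3 are not canonical. To avoid choosing them, we show that a suitable space of all choices is locally contractible.

### 6.1. Models

Fix a subset $\Gamma\subset S_k\setminus\{1\}$ and a subgroup $G\subset S_k$ that commutes with every element of $\Gamma$. The *standard diagram* consists of the objects
$$L_1=[Y_1],\qquad L_g=[Y_g]\otimes h(Y_1,Y_g)^{-1}\quad(g\in\Gamma),$$
together with the tautological maps $\lambda_g:L_1\to L_g$. It is $G$-equivariant.

Let $U\subset M$ be open and let $\mathcal C$ be a $\mathcal T$-linear category. Consider pairs $(\alpha,e)$, where $\alpha:U\to E$ is a chart and $e:\mathcal C\to\mathcal T(\widehat{\alpha U})$ is a $\mathcal T$-linear equivalence. Call two pairs equivalent if $e'e^{-1}$ is a quantization of $\alpha'\alpha^{-1}$. This is an equivalence relation by Proposition 5.3(b).

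A *marking* of $\mathcal C$ over $U$ is an equivalence class of such pairs. A marking determines quotients $\mathcal C(O)$ for all open $O\subset U^{2k}$. Hence it determines sheaves $\mathcal H(F,F')$ on $U^{2k}$.

A *model* over $U$ is a marked category with a diagram $(\lambda_g:L_1\to L_g)_{g\in\Gamma}$. We require that some representative of the marking takes this diagram to one isomorphic to the restricted standard diagram.

Let $\mathcal M(U)$ and $\mathcal J(U)$ be the $\infty$-groupoids of marked categories and of models, formed in a larger universe. They are empty if $U$ is not the domain of a chart. Markings are discrete data. For $U'\subset U$, restriction is the quotient $\mathcal C\to\mathcal C(\hat U')$ by a subcategory that the marking specifies. By the universal property of quotients, $\mathcal M$ and $\mathcal J$ are presheaves on $M$.

The group $G$ acts on $\mathcal J$ by changing the marking, $e\mapsto g_*e$. This leaves the category, the diagram and the quotients $\mathcal C(\hat U')$ unchanged. In any chart, the equivariant standard diagram gives a homotopy fixed point of $\mathcal J(U)$.

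**Proposition 6.1.** *The sheafification of $\mathcal J$ is the terminal sheaf.*

*Proof.* Equivalences of sheaves of spaces on a topological manifold are detected on stalks [L, 7.2.1.12, 7.2.3.6]. So it suffices to show that each stalk $\mathcal J_x$ is contractible.

Fix a chart at $x$ and put $\mathcal C_x=\operatorname{colim}_{U\ni x}\mathcal T(\hat U)$. Filtered colimits commute with homotopy groups and homotopy fibres. Write $GL_1\mathbb S$ for the space of automorphisms of $\mathbb S$. We study the fibre sequence
$$\mathcal F\longrightarrow\mathcal J_x\longrightarrow\mathcal M_x .$$

*The base.* The space $\mathcal M_x$ is connected by Proposition 5.3(a). Its loop space consists of germs of quantizations of the identity, and is connected by Proposition 5.3(c). By (T2) and Lemma 4.2(a), applied to the diagonal kernel,
$$\operatorname*{colim}_{U\ni x}\operatorname{End}\big(\mathrm{id}_{\mathcal T(\hat U)}\big)=\mathbb S .$$
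Thus $\Omega\mathcal M_x\simeq BGL_1\mathbb S$.

*The fibre.* The space $\mathcal F$ consists of those diagrams in $\mathcal C_x$ that are isomorphic to the image of a standard diagram under a quantization of a transition map. By Proposition 5.3(d), the objects of such a diagram are isomorphic to the standard ones.

By Lemma 4.2(a), we have $\operatorname{Hom}_{\mathcal C_x}(L_1,L_g)\simeq\mathbb S$ and $\operatorname{End}_{\mathcal C_x}(L_g)=\mathbb S$. The arrow $\lambda_g$ is a generator, since an equivalence preserves generators. The group $\operatorname{Aut}(L_g)=GL_1\mathbb S$ acts simply transitively on the space of generators. So for fixed $L_1$, the space of pairs $(L_g,\lambda_g)$ is contractible. Hence $\mathcal F\simeq B\operatorname{Aut}(L_1)=BGL_1\mathbb S$.

*The connecting map.* The map $\Omega\mathcal M_x\to\mathcal F$ is $A\mapsto A(L_1)$. On loop spaces it is induced by the unital ring map $\mathbb S=\operatorname{End}(\mathrm{id})\to\operatorname{End}(L_1)=\mathbb S$. So it is an equivalence, and $\mathcal J_x$ is contractible. ∎

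It follows that any $G$-equivariant map from $\mathcal J$ to a sheaf of spaces $\mathcal D$ determines a homotopy fixed point of $\mathcal D(M)$. Over a chart, this fixed point is the image of the standard equivariant model.

### 6.2. Construction of $(\xi,a)$

Given a model over $U$, let $F_g=\Lambda_1\cap\Lambda_g$. This is the fixed locus of $g$ in $\Lambda_1=U^k$. By Lemma 4.2(a), the arrow $\lambda_g$ induces an isomorphism $\mathbb S_{F_g}\cong\mathcal H(L_1,L_g)$.

Let $\delta:U\to\Lambda_1$ be the diagonal. Composition gives maps
$$\beta_{g,g'}:\ \delta^*\mathcal H(L_g,L_{g'})\longrightarrow\delta^*\mathcal Hom(\mathbb S_{F_g},\mathbb S_{F_{g'}}).$$
They are compatible with composition and natural in the model. They are also natural for the action of $G$, which only relabels the open subsets of $U^{2k}$.

Take $\sigma=(1\,2\cdots k)$, $\Gamma=\{\sigma,\sigma^{-1}\}$ and $G=\langle\sigma\rangle=C_k$. Then $F_\sigma=F_{\sigma^{-1}}=\delta(U)$, and we obtain
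$$b=\beta_{\sigma,\sigma^{-1}}:\ \eta=\delta^*\mathcal H(L_\sigma,L_{\sigma^{-1}})\longrightarrow\mathbb S_U .$$
By Lemma 4.2(a), $\eta$ is a locally constant sheaf of invertible spectra.

Such pairs $(\eta,b)$ form a sheaf of spaces $\mathcal D$ on $M$. Since $G$ fixes the diagonal pointwise, our map $\mathcal J\to\mathcal D$ is equivariant for the trivial action on $\mathcal D$. Proposition 6.1 now gives a pair $(\eta,b)$ on $M$ with a $G$-action, that is, a pair over $M\times BC_k$.

Define $\xi=\eta^{-1}$, and let $a:\mathbb S\to\xi$ be dual to $b$.

### 6.3. Proof of (1)

Use the standard equivariant model near $x$. By Lemma 4.2(a), the stalk $b_x$ is the composition map
$$h(Y_1,Y_\sigma)\otimes h(Y_\sigma,Y_{\sigma^{-1}})\longrightarrow h(Y_1,Y_{\sigma^{-1}}),\tag{6.1}$$
tensored with the inverse of its target.

Since $k\in\{3,4\}$, there is a splitting of real $C_k$-representations $V^k=W_0\oplus W$. Here $\sigma^2=1$ on $W_0$, and $W\cong\mathbb C^n$ with $\sigma$ acting by $e^{2\pi i/k}$. The map (6.1) is the tensor product of the corresponding maps for $W_0$ and $W$.

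For $W_0$ we have $Y_\sigma=Y_{\sigma^{-1}}$, so the map is an isomorphism.

For $W$, the three graphs meet pairwise only at $0$. For any two distinct graphs $Y,Y'$ among them, restriction $\mathbb S_Y\to\mathbb S_0$ identifies $h(Y,Y')$ with $\operatorname{Hom}(\mathbb S_0,\mathbb S_{Y'})$. After cancelling $\operatorname{Hom}(\mathbb S_0,\mathbb S_{Y_{\sigma^{-1}}})$, the map (6.1) becomes
$$\operatorname{Hom}(\mathbb S_0,\mathbb S_{Y_\sigma})\longrightarrow\operatorname{Hom}(\mathbb S_0,\mathbb S_0).$$
Since $Y_\sigma\cong W$ equivariantly, this is the map $S^{-W}\to\mathbb S$ dual to the zero section. This proves (1).

### 6.4. Proof of (2)

Choose a permutation $\rho$ and a subgroup $G'\subset C_k$ as follows:

- for $k=3$, let $\rho=(12)$ and $G'=1$;
- for $k=4$, let $\rho=(12)(34)$ and $G'=\langle\sigma^2\rangle$.

In both cases $G'$ commutes with $\rho$, and $F_\rho=U\times U$. For $k=4$, the element $\sigma^2$ exchanges the two factors of $F_\rho$.

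We claim that *$Y_\rho$ lies between any two of $Y_1$, $Y_\sigma$, $Y_{\sigma^{-1}}$.* Let $\ell(g)$ be $k$ minus the number of cycles of $g$. Then $Y_g\cap Y_{g'}$ has codimension $n\ell(g^{-1}g')$ in each of the two graphs. Directly,
$$\ell(\sigma^{\pm1})=k-1,\qquad\ell(\rho)=k-2,\qquad\ell(\sigma^{\pm1}\rho)=1,\qquad\ell(\sigma^2)=2 .$$
So for distinct $g,g'\in\{1,\sigma,\sigma^{-1}\}$,
$$\ell(g^{-1}g')=\ell(g^{-1}\rho)+\ell(\rho^{-1}g').$$
The subspace $Y_g\cap Y_\rho\cap Y_{g'}$ has codimension at most $n\ell(g^{-1}\rho)+n\ell(\rho^{-1}g')$ in $Y_\rho$. It is contained in $Y_g\cap Y_{g'}$, so by the identity above the two coincide and the bound is attained. Hence $Y_g\cap Y_{g'}\subset Y_\rho$, and $Y_g\cap Y_\rho$ and $Y_\rho\cap Y_{g'}$ span $Y_\rho$. This proves the claim.

Let $\mathcal J'$ be the presheaf of models for $\Gamma'=\{\sigma,\sigma^{-1},\rho\}$, with its $G'$-action. For such a model, the claim and Lemma 4.2(a),(c) show that composition is an isomorphism
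$$\delta^*\mathcal H(L_\sigma,L_\rho)\otimes\delta^*\mathcal H(L_\rho,L_{\sigma^{-1}})\xrightarrow{\ \sim\ }\eta .$$
By the claim, each triple $Y_1,Y_\rho,Y_{\sigma^{\pm1}}$ consists of coordinate subspaces for a common basis. So Lemma 4.2(b) gives isomorphisms
$$\beta_{\sigma,\rho}:\ \delta^*\mathcal H(L_\sigma,L_\rho)\xrightarrow{\ \sim\ }\Delta^!\mathbb S_{U\times U},\qquad
\beta_{\rho,\sigma^{-1}}:\ \delta^*\mathcal H(L_\rho,L_{\sigma^{-1}})\xrightarrow{\ \sim\ }\mathbb S_U .$$
The generator of the last sheaf is the restriction map $\mathbb S_{U\times U}\to\Delta_*\mathbb S_U$.

The maps $\beta$ respect composition. Hence these three isomorphisms identify $b:\eta\to\mathbb S_U$ with the natural map $\Delta^!\mathbb S\to\Delta^*\mathbb S$. The identification is natural in the model and is $G'$-equivariant.

Let $\mathcal D'$ be the sheaf of pairs $(\eta,b)$ equipped with such an identification, where $G'$ acts through its action on $M\times M$. We have lifted the composite $\mathcal J'\to\mathcal J\to\mathcal D$ to a $G'$-equivariant map $\mathcal J'\to\mathcal D'$.

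By Proposition 6.1, both $\mathcal J'$ and $\mathcal J$ sheafify to the terminal sheaf. So the global pair of §6.2 is $G'$-equivariantly isomorphic to $\Delta^!\mathbb S\to\Delta^*\mathbb S$. Dualizing gives $(\xi,a)\cong(\tau_M,a_M)$ over $M\times BG'$. This proves (2) and completes the proof of Theorem B. ∎
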